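\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\cU}{{\mathscr U}}
\newcommand{\cL}{{\mathscr L}}
\newcommand{\cV}{{\mathscr V}}
\newcommand{\cZ}{{\mathscr Z}}
\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\sgn}{sgn}

\allowdisplaybreaks

\begin{document}

\title{Comparison for all actions of amenable groups}
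\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every action of a countable amenable group on a compact metrizable space
has comparison. No assumption of minimality, freeness, or finite-dimensionality is needed,
nor any small boundary, marker, or Rokhlin property.
The proof first establishes comparison up to an absolute multiplicity, by orienting
graphs over a factor generated by a single function. It then removes the multiplicity
by means of a geodesic forest whose ties are controlled by a free group of M{\"o}bius
transformations. It follows that a free action is almost finite exactly when it has the small
boundary property. We show furthermore that a minimal action has the uniform Rokhlin property
whenever its almost one-to-one factors are essentially free, and deduce that the crossed
product of a free minimal distal action of any countably infinite amenable group is classifiable.
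\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

An invariant measure is the obvious obstruction to cutting a set into finitely many pieces
and moving them disjointly into another set by means of a group action.
In topological dynamics, the assertion that there is no other obstruction is called
\emph{comparison}: if $A$ and $B$ are open sets and $\mu(A)<\mu(B)$ for every invariant Borel
probability measure $\mu$, then every closed subset of $A$ should be covered by finitely
many open sets having pairwise disjoint translates inside $B$.
Glasner and Weiss proved this for minimal homeomorphisms of the Cantor set \cite{GlaWei95}.
The property became a basic tool in the study of crossed products through the work of Kerr
\cite{Ker20}, where it is the dynamical counterpart of strict comparison, with almost
finiteness as the counterpart of $\cZ$-stability. Kerr and Szab{\'o} then showed that a free
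action of an amenable group is almost finite if and only if it has both comparison and
the small boundary property \cite{KerSza20}. The second condition is a real restriction, as it
forces the mean dimension to vanish. The question has been whether the first is a
restriction at all.

Most of the progress on this question has taken place in finite dimensions.
Downarowicz and Zhang treated zero-dimensional actions of groups of locally subexponential
growth \cite{DowZha23}, and Kerr and Naryshkin treated free finite-dimensional actions of
elementary amenable groups \cite{KerNar}. Recently Glasner and Liu proved comparison
for all actions of countably infinite amenable groups on zero-dimensional spaces, and deduced
almost finiteness for free actions on finite-dimensional spaces \cite{GlaLiu26}.
Elek and Tim{\'a}r \cite{EleTim26} and Liu, Ma, and Wu \cite{LiuMaWu26} obtained comparison for
minimal amenable ample groupoids. In infinite dimensions, Naryshkin proved comparison for
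minimal actions of groups of polynomial growth \cite{Nar22} and, for certain groups, under
marker or Rokhlin hypotheses \cite{Nar24}. For nonamenable groups comparison can fail
\cite{BolPra26}. See \cite{Gar26} for a survey.

Our main result answers the question for amenable groups.

\begin{theoremi}[Theorem~\ref{T-comparison}]\label{T-A}
Every action of a countable amenable group on a compact metrizable space has comparison.
\end{theoremi}

The difficulty in higher dimensions is that a choice among finitely many translations cannot
be made continuously. The pieces must overlap, and the overlaps use up room in $B$.
One ordinarily pays for them out of a small open set held in reserve, which requires
a bound on their multiplicity together with some way of producing small sets that meet every
orbit, such as minimality or markers. A general action offers neither.
It may have fixed points, and even a free $\Zb$-action may fail to have markers \cite{TsuTsuYos22}.
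The proof deals with these two problems in turn.

We first prove comparison up to multiplicity ten (Theorem~\ref{T-ten}).
A F{\o}lner average gives a subequivalence between $2^k$ copies of the two sets, and we halve
the number of copies $k$ times. Each halving is an orientation problem on a graph.
We carry out all of the halvings in a factor generated by one function supported in the target.
In this factor, the overlaps occurring in a single step can be absorbed by one copy of the
target, however complicated the step may be. The errors are then halved along with everything
else, and so remain bounded. Descending from $3^k$ and $2^k$ one power at a time,
as we do along the way, is a device that appears in \cite{EleTim26}, and the reduction of degree
splitting to sinkless orientations is familiar in distributed computing \cite{GhaSu17}.
The use of distinct thresholds in different coordinates to control overlaps is found in
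Meyerovitch's work on dynamical dimension \cite{Mey26}.

To remove the multiplicity we must divide $B$ by ten. This cannot be done globally, but it
can be done in an arbitrarily large orbit neighbourhood of a sufficiently small set $A$
(Proposition~\ref{P-division}). The points of $B$ are moved along geodesics towards $A$ and
collected at regular intervals. A point is lost when two geodesics tie, and for an ordinary
word metric this can happen everywhere. We replace the addition of edge lengths by the
composition of M{\"o}bius transformations which generate a free group. Since the point stabilizers
in this group are cyclic, each component of the graph of geodesic edges has at most one cycle.
This forces ties to be rare in every sufficiently large F{\o}lner set.

The argument is self-contained and does not use the zero-dimensional theorem of \cite{GlaLiu26}.
In combination with \cite{KerSza20,Ker20} it gives the following, the second part of which
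was predicted in the introduction to \cite{KerSza20}.

\begin{theoremi}[Corollary~\ref{C-af}]\label{T-B}
A free action of a countably infinite amenable group on a compact metrizable space is almost
finite if and only if it has the small boundary property. If such an action has the small boundary
property and is minimal, then its crossed product is $\cZ$-stable and is classified by the
Elliott invariant.
\end{theoremi}

This leaves the problem of recognizing the small boundary property. Mean dimension zero is
not enough for free actions in general \cite{DraLev25,Mey26}, but it is enough in the presence of
Niu's uniform Rokhlin property \cite{Niu22}. We show that the latter can be verified one group
element at a time (Theorem~\ref{T-URP}), and obtain the following for arbitrary amenable groups.

\begin{theoremi}[Theorem~\ref{T-almost 11} and Corollaries~\ref{C-mdim} and \ref{C-distal}]\label{T-C}
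Let $G$ be a countably infinite amenable group and $G\curvearrowright X$ a free minimal action
whose almost one-to-one factors are all essentially free. Then the action has the uniform Rokhlin
property, and it is almost finite if and only if it has mean dimension zero.
In particular, every free minimal distal action of $G$ is almost finite and has a
classifiable crossed product.
\end{theoremi}

We have not been able to remove the hypothesis on the factors in Theorem~\ref{T-C}.
Thus we do not decide whether mean dimension zero implies the small boundary property for all
free minimal actions of amenable groups. Any counterexample would have to be an almost one-to-one
extension of an action which is topologically free but not essentially free.
Actions of the latter kind do exist \cite{Jos24}.

\section{General terminology and notation}\label{S-notation}

Throughout the paper $G$ is a countable amenable group with identity $e$, and
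$G\curvearrowright X$ is a continuous action on a nonempty compact metrizable space.
We write $M_G(X)$ for the set of invariant Borel probability measures, and $sf$ for the
translate $x\mapsto f(s^{-1}x)$ of a function $f$.
For $A\subseteq X$, a finite set $F\subseteq G$, and $x\in X$ we put
\[
|A|_{F,x} = |\{ t\in F : tx\in A \}| .
\]
This counts group elements, not points, so that stabilizers need no special attention.

The \emph{capacity} of a Borel set is $\capa(A)=\sup_{\mu\in M_G(X)}\mu(A)$.
The function $\mu\mapsto\mu(A)$ is upper semicontinuous when $A$ is closed and lower semicontinuous
when $A$ is open. Hence if closed sets $A_n$ decrease to $A$ then $\capa(A_n)\to\capa(A)$.
If $A$ is closed with $\capa(A)<\eps$ and $B$ is open with $\inf_{\mu\in M_G(X)}\mu(B)>\gamma$,
then every sufficiently left invariant nonempty finite set $F\subseteq G$ satisfies
\begin{equation}\label{E-density}
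|A|_{F,x}\leq\eps|F| \quad\text{and}\quad |B|_{F,x}\geq\gamma|F|
\end{equation}
for all $x\in X$ (Lemma~3.2 and Proposition~3.3 of \cite{KerSza20}).

For a closed set $A$ and an open set $B$ we write $A\prec B$ if there are open sets
$U_1,\dots,U_n$ covering $A$ and $s_1,\dots,s_n\in G$ such that the sets $s_iU_i$ are pairwise
disjoint and contained in $B$. The action has \emph{comparison} if, whenever $A_0$ and $B$ are
nonempty open sets with $\mu(A_0)<\mu(B)$ for all $\mu\in M_G(X)$, one has $A\prec B$ for every
closed set $A\subseteq A_0$.

The \emph{factor generated by} a continuous function $\varphi:X\to\Rb$ is the image of the map
$x\mapsto(\varphi(tx))_{t\in G}$, with the shift action. We also regard $\varphi$ as a function on
this factor, where its translates separate points.

An \emph{open castle} is a finite family of pairs $(V_i,S_i)$, with $V_i\subseteq X$ open and
$S_i\subseteq G$ finite, such that the \emph{levels} $sV_i$, indexed by $i$ and $s\in S_i$, are
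pairwise disjoint. The sets $S_i$ are its \emph{shapes}. The action has the
\emph{uniform Rokhlin property} if for every finite set $K\subseteq G$ and $\delta>0$ there is an
open castle with $|KS_i\Delta S_i|<\delta|S_i|$ for all $i$ and
$\capa(X\setminus\bigsqcup_i S_iV_i)<\delta$. It has the \emph{small boundary property} if the open
sets whose boundaries have capacity zero form a basis. It is \emph{essentially free} if the fixed
point set of every $s\neq e$ has capacity zero. For almost finiteness, which we will only use
through quoted results, see Section~2 of \cite{KerSza20}.

\section{Subequivalence of semicontinuous functions}\label{S-subequivalence}

Since we will be working with multiple copies of sets, it is convenient to express subequivalence
in terms of functions, in the spirit of the type semigroup of \cite{Ma21}.
Write $\cU$ for the set of upper semicontinuous functions $X\to\{0,1,2,\dots\}$ and $\cL$ for the
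set of bounded lower semicontinuous ones. These are the finite sums of indicator functions of closed
sets and of open sets, respectively.

\begin{definition}
For $f\in\cU$ and $g\in\cL$ we write $f\prec g$ if there are closed sets $C_1,\dots,C_n$ and
$s_1,\dots,s_n\in G$ such that $f\leq\sum_i 1_{C_i}$ and $\sum_i 1_{s_iC_i}\leq g$.
\end{definition}

Such relations can be added together and pulled back along factor maps. They persist if we
decrease $f$ or increase $g$, and $f\leq g$ implies $f\prec g$.

\begin{lemma}\label{L-thicken}
Let $A_1,\dots,A_n$ be closed sets and $g\in\cL$. If $\sum_i 1_{A_i}\leq g$, or if
$\sum_i 1_{A_i}\prec g$, then the same relation holds with each $A_i$ replaced by a suitable closed
neighbourhood of itself.
\end{lemma}

\begin{proof}
Let $A_i^\eta$ be the closed $\eta$-neighbourhood of $A_i$ in a compatible metric. In the first case,
the closed sets on which $\sum_i 1_{A_i^\eta}-g\geq 1$ decrease to the empty set as $\eta\to0$, and so
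one of them is empty. In the second case, take witnesses $C_j$ and $s_j$. By the first case we may
enlarge the $C_j$ so that $\sum_i 1_{A_i}\leq\sum_j 1_{\interior C_j}$, and we then apply the first
case to this inequality.
\end{proof}

\begin{lemma}\label{L-refine}
Let $A_1,\dots,A_m$ be closed sets and $B_1,\dots,B_n$ open sets with
$\sum_i 1_{A_i}\leq\sum_j 1_{B_j}$. Then there are closed sets $A_{ij}\subseteq B_j$ such that
$A_i=\bigcup_j A_{ij}$ for each $i$ and the sets $A_{1j},\dots,A_{mj}$ are pairwise disjoint for each $j$.
\end{lemma}

\begin{proof}
We induct on the number of pairs $(i,j)$ with $A_i\cap B_j\neq\emptyset$. If there are none then
every $A_i$ is empty. Otherwise we may suppose that $(1,1)$ is such a pair. Replacing $A_1$ by
$A_1\setminus B_1$ and $B_1$ by $B_1\setminus A_1$ preserves the inequality and lowers the number of
pairs, so we obtain sets $A_{ij}'$ for the modified families. Note that $A_{11}'=\emptyset$.
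For $j\neq1$ choose a closed neighbourhood $N_j\subseteq B_j$ of $A_{1j}'$ which is disjoint from
$A_{ij}'$ for all $i\neq1$. Set $A_{1j}=A_1\cap N_j$ for $j\neq1$, set $A_{ij}=A_{ij}'$ for $i\neq1$, and set
\[
A_{11}=A_1\setminus\bigcup_{j\neq1}\interior N_j .
\]
Then $A_{11}\subseteq A_1\cap B_1$, while $A_{i1}\subseteq B_1\setminus A_1$ for $i\neq1$, and so all of
the requirements are met.
\end{proof}

\begin{lemma}\label{L-pieces}
Let $A_1,\dots,A_m$ be closed sets and $B_1,\dots,B_n$ open sets. Then
$\sum_i 1_{A_i}\prec\sum_j 1_{B_j}$ if and only if there are open sets $U_{i,j,s}$ for $s\in G$, all but
finitely many empty, such that $A_i\subseteq\bigcup_{j,s}U_{i,j,s}$ for each $i$ and, for each $j$, the sets
$sU_{i,j,s}$ indexed by $(i,s)$ are pairwise disjoint and contained in $B_j$.
\end{lemma}

\begin{proof}
For the ``if'' part, shrink the covers to closed ones. Conversely, take witnesses $C_k$ and $s_k$.
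By Lemma~\ref{L-refine} we can write $C_k=\bigcup_j C_{kj}$ with $C_{kj}$ closed so that for each $j$
the sets $s_kC_{kj}$ are pairwise disjoint subsets of $B_j$. Take open sets $O_{kj}\supseteq C_{kj}$ with
the same property. As $\sum_i 1_{A_i}\leq\sum_{k,j}1_{O_{kj}}$, Lemma~\ref{L-refine} gives closed sets
$A_{ikj}\subseteq O_{kj}$ which cover $A_i$ for fixed $i$ and are pairwise disjoint for fixed $(k,j)$.
Let $U_{i,j,s}$ be a small open neighbourhood of the union of the $A_{ikj}$ with $s_k=s$.
\end{proof}

In particular $1_A\prec1_B$ means the same as $A\prec B$. The condition in Lemma~\ref{L-pieces} is
unaffected by translating the sets $A_i$ and $B_j$ individually. Thus for finite families $f_i\in\cU$
and $g_j\in\cL$ and any $s_i,t_j\in G$ we have
\begin{equation}\label{E-translate}
\sum_i f_i\prec\sum_j g_j \quad\Longleftrightarrow\quad \sum_i s_if_i\prec\sum_j t_jg_j .
\end{equation}

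We next reduce comparison to the case of a set of small capacity. The greedy procedure is a standard
one (compare Lemma~8.3 of \cite{KerSza20} and \cite{Nar22}). Applied to a closed set and an open set, it
loses nothing at the boundaries.

\begin{lemma}\label{L-greedy}
Let $A$ be closed and $B$ open with $\mu(A)<\mu(B)$ for all $\mu\in M_G(X)$. Then there is a
$\gamma>0$ such that for every $\eps>0$ there are a closed set $A'$ and an open set $B'$ for which
$\capa(A')<\eps$, $\inf_{\mu\in M_G(X)}\mu(B')\geq\gamma$, and $A'\prec B'$ implies $A\prec B$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the minimum of the lower semicontinuous function $\mu\mapsto\mu(B)-\mu(A)$ on $M_G(X)$.
Let $s_1,s_2,\dots$ list the elements of $G$. Set $A_0=A$ and $B_0=B$, and define
\[
A_n=A_{n-1}\setminus s_n^{-1}B_{n-1},\qquad B_n=B_{n-1}\setminus s_nA_{n-1} .
\]
Then $A_n$ is closed, $B_n$ is open, and $\mu(B_n)-\mu(A_n)=\mu(B)-\mu(A)\geq\gamma$ for all $\mu\in M_G(X)$.
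If $A_n\prec B_n$ then $N\prec B_n$ for some closed neighbourhood $N$ of $A_n$. Since $s_n$ maps
the closed set $A_{n-1}\setminus\interior N$ into $B_{n-1}\setminus B_n$, it follows that $A_{n-1}\prec B_{n-1}$.

It remains to show that $A_\infty=\bigcap_n A_n$ has capacity zero. The invariant Borel set $GA_\infty$ is
disjoint from $B_\infty=\bigcap_n B_n$. If it had positive measure for some invariant measure, then by
conditioning on it we would obtain a $\nu\in M_G(X)$ with $\nu(B_\infty)=0$. This is impossible because
$\nu(B_n)\geq\gamma$ for all $n$.
\end{proof}

\section{Orienting compact graphs}\label{S-graphs}

A subequivalence $df\prec2g$ suggests a graph whose vertices are the units of $f$ and whose edges
are the units of $g$: each vertex lays claim to $d$ edges, and each edge is claimed at most twice.
If every vertex can be given an edge of its own then $f\prec g$. In this section we study this problem
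under the assumption that the claims are locally constant.

\begin{definition}\label{D-wiring}
Let $g=\sum_{j\in J}1_{B_j}$ with $J$ finite and each $B_j$ open. A \emph{$d$-wiring into $g$} consists
of a finite set $I$, a closed set $\Sigma\subseteq X\times I$ of \emph{vertices}, and locally constant maps
\[
\kappa:H\to G,\qquad j:H\to J,\qquad c:H\to\{0,1\}
\]
on the space $H=\Sigma\times\{1,\dots,d\}$ of \emph{half-edges}, subject to the following conditions.
For $h=(x,i,a)\in H$ we require that $\kappa(h)x\in B_{j(h)}$, and, writing $\tau(h)=(\kappa(h)x,j(h))$,
we require the map $h\mapsto(\tau(h),c(h))$ to be injective.
\end{definition}

Fix such a wiring. We say that the half-edge $(v,a)$ lies \emph{at} the vertex $v$ and has \emph{index} $a$.
Two distinct half-edges are \emph{partners} if they have the same image under $\tau$. A half-edge has at
most one partner. Since partners have different values of $c$, the set of pairs of partners is closed in $H\times H$.

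A closed set $Y\subseteq\Sigma$ is \emph{solvable} if there is a closed set $P\subseteq H$, called a
\emph{solution}, which projects onto $Y$ and contains no pair of partners.
For closed $Y\subseteq\Sigma$ define $n_Y\in\cU$ by $n_Y(x)=|\{i:(x,i)\in Y\}|$. Partitioning a solution
according to the values of $i$, $a$, $\kappa$, and $j$, we see that
\begin{equation}\label{E-solvable}
Y\text{ is solvable}\quad\Longrightarrow\quad n_Y\prec g .
\end{equation}
A closed set $Y\subseteq\Sigma$ is \emph{regular} if every half-edge at a vertex of $Y$ has a partner at a
vertex of $Y$.

\begin{lemma}\label{L-minimal}
Every unsolvable closed subset of $\Sigma$ contains a minimal unsolvable closed set, and every minimal
unsolvable closed set is regular.
\end{lemma}

\begin{proof}
Solvability passes to closed subsets. It also passes to a small closed neighbourhood in $\Sigma$, because
a small closed neighbourhood of a solution contains no pair of partners. By compactness the intersection
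of a chain of unsolvable closed sets is therefore unsolvable, and Zorn's lemma gives the first assertion.

Let $Y$ be minimal and write $H_Y=Y\times\{1,\dots,d\}$. The set $Q$ of half-edges in $H_Y$ with no partner
in $H_Y$ is relatively open, as is its projection $U\subseteq Y$. If $Q$ is nonempty then $Y\setminus U$
has a solution. Enlarge this to a closed neighbourhood $P$ in $H_Y$ containing no pair of partners.
The projection of $P$ is a neighbourhood of $Y\setminus U$ in $Y$, and so the rest of $Y$ is covered by the
projection of a compact set $Q'\subseteq Q$. Then $P\cup Q'$ is a solution for $Y$, a contradiction.
\end{proof}

Let $Y$ be regular. The map $h\mapsto\bar h$ sending a half-edge to its partner is an involution of $H_Y$
without fixed points, and it is continuous since its graph is closed. A \emph{walk} of length $l\geq0$
from $v\in Y$ is a sequence $h_1,\dots,h_l$ in $H_Y$ such that $h_1$ lies at $v$, and $h_{k+1}$ lies at the
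same vertex as $\bar h_k$ but is different from $\bar h_k$. It \emph{ends} at the vertex of $\bar h_l$
(at $v$ if $l=0$), and its \emph{reverse} is the walk $\bar h_l,\dots,\bar h_1$.
A walk is determined by $v$ and its sequence of indices. A given sequence of indices defines a walk for a
clopen set of vertices $v$, and the half-edges of this walk depend continuously on $v$.

To break symmetry without assuming freeness, we use the free group on the symbols $\xi_{a,a'}$ for
$1\leq a,a'\leq d$, equipped with a left-invariant total order (see \cite{ClaRol16}). If $h\in H_Y$ has
index $a$ and $\bar h$ has index $a'$, put $\xi(h)=\xi_{a,a'}$ when $c(h)=0$ and $\xi(h)=\xi_{a',a}^{-1}$
when $c(h)=1$. Then $\xi$ is locally constant, $\xi(\bar h)=\xi(h)^{-1}$, and $\xi(h)$ determines the index
of $h$. Hence the \emph{word} $\xi(h_1)\cdots\xi(h_l)$ of a walk is reduced, and distinct walks from the
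same vertex have distinct words.

\begin{lemma}\label{L-order}
Let $Y$ be regular, let $E\subseteq H_Y$ be a clopen set invariant under $h\mapsto\bar h$, and let $L\in\Nb$.
Call $v\in Y$ a \emph{peak} if every walk in $E$ from $v$ with length between $1$ and $L$ has word less
than the identity. Then the peaks form a clopen subset of $Y$ whose complement in $Y$ has a solution
contained in $E$.
\end{lemma}

\begin{proof}
The set of words of walks in $E$ from $v$ of length at most $L$ is a locally constant function of $v$.
For $v$ not a peak, let $p(v)$ be the first half-edge of the walk with the largest word. The range of $p$ is
clopen, and we need only check that it contains no pair of partners.
Suppose that $p(v')$ is the partner of $p(v)$, and put $\xi=\xi(p(v))$. Write the largest words at $v$ and
$v'$ as $\xi u$ and $\xi^{-1}u'$. Then $u$ is the word of a competing walk from $v'$, possibly empty, which
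does not begin with $p(v')$, and so $u<\xi^{-1}u'$. Symmetrically $u'<\xi u$. These two inequalities
contradict left invariance.
\end{proof}

The next proposition uses amenability in an essential way (compare \cite{Mar16}).
The second half of its proof is a finitary form of a familiar argument about trees and amenable
equivalence relations \cite{Ada90}.

\begin{proposition}\label{P-three}
For every $3$-wiring the set $\Sigma$ is solvable.
\end{proposition}

\begin{proof}
Suppose not, and take a minimal unsolvable closed set $Y$, which is regular by Lemma~\ref{L-minimal}.
For $h\in H_Y$ put $\omega(h)=\kappa(\bar h)^{-1}\kappa(h)$. This function is locally constant and
satisfies $\omega(\bar h)=\omega(h)^{-1}$, and $\omega(h)$ carries the $X$-coordinate of $h$ to that of $\bar h$.
The \emph{displacement} of a walk $h_1,\dots,h_l$ is $\omega(h_l)\cdots\omega(h_1)$. A \emph{cycle} is a
nonempty walk with displacement $e$ whose two ends have the same $I$-coordinate, and hence coincide.
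For a fixed sequence of indices this is a clopen condition on the starting vertex.

Suppose first that cycles exist, and let $L$ be their least length. A cycle $h_1,\dots,h_L$ has
$h_1\neq\bar h_L$, for otherwise $L\geq3$ and $h_2,\dots,h_{L-1}$ is a shorter cycle. Thus its cyclic
rotations are cycles, as is its reverse. It follows that the set $E$ of half-edges occurring in cycles of
length $L$ is clopen and invariant under $h\mapsto\bar h$. Let $U\subseteq Y$ be its projection.
From each $v\in U$ there are walks in $E$ of length $L$ with mutually inverse words, and so no point of $U$
is a peak. By Lemma~\ref{L-order} the set $U$ has a solution contained in $E$, and by minimality
$Y\setminus U$ has a solution. The partners of elements of $E$ lie at vertices of $U$, and so the union of
the two solutions is a solution for $Y$, a contradiction.

So there are no cycles. The walks from a vertex $v$ form a tree under one-step extension. They are
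distinguished from one another by their displacement together with the $I$-coordinate of their end, since
two walks with the same data would combine to give a cycle after cancelling their common final segment.
Choose a nonempty finite set $F\subseteq G$ such that $|\{t\in F:\omega(h)t\in F\}|>\frac23|F|$ for all
$h\in H_Y$. For $v\in Y$ and $t\in F$ let $T(v,t)$ be the set of walks from $v$ all of whose initial segments
have displacement in $Ft^{-1}$. This is a finite subtree containing the empty walk, and its set of index
sequences is locally constant in $v$. For a half-edge $h$ at $v$ let $m(h,t)$ be the proportion of the walks
in $T(v,t)$ which begin with $h$.

Suppose that $\omega(h)t\in F$, and let $v'$ be the vertex of $\bar h$. Moving the root across $h$ identifies
$T(v,t)$ with $T(v',\omega(h)t)$, and the walks beginning with $h$ correspond to those not beginning with
$\bar h$. Therefore $m(h,t)+m(\bar h,\omega(h)t)=1$. The locally constant function
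$m(h)=|F|^{-1}\sum_{t\in F}m(h,t)$ thus satisfies
\[
\sum_{a=1}^3 m(v,a)\leq1 \qquad\text{and}\qquad m(h)+m(\bar h)>\tfrac23
\]
for all $v\in Y$ and $h\in H_Y$. Consequently $\{h\in H_Y:m(h)\leq\frac13\}$ is a solution for $Y$, which is
again a contradiction.
\end{proof}

\begin{proposition}\label{P-two}
For every $2$-wiring into $g$ and every $L\in\Nb$ there are closed sets $Y'$ and $Y''$ with
$\Sigma=Y'\cup Y''$ such that $n_{Y'}\prec g$ and $Ln_{Y''}\prec2g$.
\end{proposition}

\begin{proof}
Let $Z$ be the closure of the union of all regular sets. It is regular, by compactness and the fact that the
partner relation is closed. Let $R$ be the set of peaks given by Lemma~\ref{L-order} for $Z$, $E=H_Z$, and $L$.
For $v\in R$ let $h_1(v),\dots,h_L(v)$ be the unique walk of length $L$ with $h_1(v)=(v,1)$.

We claim that $(v,k)\mapsto h_k(v)$ is injective. Suppose that $h_k(v)=h_l(v')$ with $k\leq l$. As $d=2$,
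a half-edge in a walk determines its predecessor, and so $h_1(v)=h_{l-k+1}(v')$. If $k<l$ then there is a walk
of length $l-k$ from $v'$ to $v$. Its word and the inverse of its word would both be less than the identity,
since $v$ and $v'$ are peaks. Hence $k=l$ and $v=v'$.

The map $(v,k)\mapsto(\tau(h_k(v)),c(h_k(v)))$ is thus injective, and on $X$-coordinates it is implemented by
locally constant elements of $G$. Therefore $Ln_R\prec2g$, and by Lemma~\ref{L-thicken} we have $Ln_{Y''}\prec2g$
for some closed neighbourhood $Y''$ of $R$ in $\Sigma$. Put $Y'=\Sigma\setminus\interior Y''$. Every regular subset
of $Y'$ lies in the solvable set $Z\setminus R$, and so $Y'$ is solvable by Lemma~\ref{L-minimal}.
Now apply \eqref{E-solvable}.
\end{proof}

\section{Comparison up to a bounded multiplicity}\label{S-bounded}

Our aim in this section is to prove Theorem~\ref{T-ten}. Until we reach that theorem we assume that there is a
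continuous function $\varphi:X\to[0,\infty)$ whose translates separate the points of $X$, and we write $b$ for
the indicator function of the open set $\{\varphi>0\}$.

\begin{lemma}\label{L-walls}
For $k=1,\dots,n$ let $\cV_k$ be a finite open cover of a closed set $A_k$. Then there are closed sets
$W_1,\dots,W_n$ with $\sum_k 1_{W_k}\prec b$ such that each $A_k\setminus\interior W_k$ is a finite disjoint union
of closed sets, each of which is contained in a member of $\cV_k$.
\end{lemma}

\begin{proof}
By compactness there are a finite set $E\subseteq G$ and a $\delta>0$ such that, for each $k$, every nonempty subset
of $A_k$ on which the functions $x\mapsto\varphi(tx)$ for $t\in E$ vary by at most $\delta$ lies in a member of
$\cV_k$. Choose pairwise disjoint finite sets $T_{k,t}\subseteq(0,\infty)$, for $1\leq k\leq n$ and $t\in E$, each of
which cuts $[0,\|\varphi\|]$ into intervals of length at most $\delta$. The closed sets $\varphi^{-1}(T_{k,t})$ are
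pairwise disjoint and contained in $\{\varphi>0\}$, and so the sets
$W_k'=\bigcup_{t\in E}t^{-1}\varphi^{-1}(T_{k,t})$ satisfy $\sum_k 1_{W_k'}\prec b$. Enlarge them to closed
neighbourhoods $W_k$ using Lemma~\ref{L-thicken}, and partition $A_k\setminus\interior W_k$ according to which
component of $\Rb\setminus T_{k,t}$ contains $\varphi(tx)$ for each $t\in E$.
\end{proof}

\begin{lemma}\label{L-halve}
Let $f\in\cU$ and $n\in\Nb$.
\begin{enumerate}
\item If $3f\prec2nb$ then $f\prec(n+1)b$.
\item If $2f\prec2nb$ then $f\prec(n+4)b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $f=\sum_{i\in I}1_{A_i}$ with each $A_i$ closed, and put $B=\{\varphi>0\}$. Suppose that $df\prec2nb$, where
$d$ is $2$ or $3$. By Lemma~\ref{L-pieces} there are finitely many open sets $U_{i,a,j,c,s}$, where $1\leq a\leq d$,
$1\leq j\leq n$, $c\in\{0,1\}$, and $s\in G$, which cover $A_i$ for each fixed $(i,a)$ and whose translates
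$sU_{i,a,j,c,s}$ are pairwise disjoint subsets of $B$ for each fixed $(j,c)$. Apply Lemma~\ref{L-walls} to these
$d|I|$ covers to get sets $W_{i,a}$, and put
\[
\Sigma=\Big\{(x,i):x\in A_i\setminus\bigcup_a\interior W_{i,a}\Big\}.
\]
The partitions in Lemma~\ref{L-walls} assign to each $(x,i,a)$ with $(x,i)\in\Sigma$, in a locally constant way, a
triple $(j,c,s)$ such that $x\in U_{i,a,j,c,s}$. Taking $\kappa=s$, this is a $d$-wiring into $nb$. Moreover
\begin{equation}\label{E-error}
f\leq n_\Sigma+\sum_{i,a}1_{W_{i,a}}\qquad\text{and}\qquad\sum_{i,a}1_{W_{i,a}}\prec b .
\end{equation}
Assertion (i) now follows from Proposition~\ref{P-three} and \eqref{E-solvable}.

For $f'\in\cU$ and $k\geq1$, assertion (i) shows that $3^kf'\prec(2^k+2)b$ implies $3^{k-1}f'\prec(2^{k-1}+2)b$, and
hence by induction that $f'\prec3b$. To prove (ii), choose $k$ with $2^k\geq2n$ and apply Proposition~\ref{P-two} with
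$L=3^k$. Then $n_{Y'}\prec nb$ and, by what we have just observed, $n_{Y''}\prec3b$. Together with \eqref{E-error} this
yields $f\prec(n+4)b$.
\end{proof}

\begin{proposition}\label{P-nine}
Let $f\in\cU$ and $k\geq0$. If $2^kf\prec2^kb$ then $f\prec9b$.
\end{proposition}

\begin{proof}
For $l\geq1$, Lemma~\ref{L-halve}(ii) shows that $2^lf\prec(2^l+8)b$ implies $2^{l-1}f\prec(2^{l-1}+8)b$.
Apply this for $l=k,k-1,\dots,1$.
\end{proof}

We now return to an arbitrary action.

\begin{theorem}\label{T-ten}
Let $A\subseteq X$ be closed and $V\subseteq X$ open. Suppose that there is a nonempty finite set
$\Lambda\subseteq G$ such that $4|A|_{\Lambda,x}\leq|V|_{\Lambda,x}$ for all $x\in X$. Then $1_A\prec10\cdot1_V$.
\end{theorem}

\begin{proof}
Put $E=\Lambda\Lambda^{-1}$. Given a finite set $F\subseteq G$, summing the hypothesis over the points $tx$ for
$t\in\Lambda^{-1}F$ and dividing by $|\Lambda|$ gives
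\begin{equation}\label{E-Hall}
4|A|_{F,x}\leq|V|_{EF,x} .
\end{equation}

We begin by moving $A$ into $V$, allowing multiplicities. Take a continuous function $\theta:X\to[0,\frac12]$ with
$\{\theta>0\}=V$, and write $E=\{t_1,\dots,t_p\}$. By \eqref{E-Hall} for $F=\{e\}$ and compactness, there is a
$\delta>0$ such that $\max_i\theta(t_ix)>\delta$ for all $x\in A$. Choose distinct numbers
$\delta_1,\dots,\delta_p\in(0,\delta)$. The sets $\theta^{-1}(\delta_i)$ are pairwise disjoint subsets of $V$, and so
$\bigcup_i t_i^{-1}\theta^{-1}(\delta_i)$ has a closed neighbourhood $W$ with $1_W\prec1_V$. Let $A_i$ be the set of all
$x\in A\setminus\interior W$ for which $i$ is the least index with $\theta(t_ix)>\delta_i$. These sets are closed and
partition $A\setminus\interior W$, and $t_iA_i\subseteq V$. By \eqref{E-translate} it suffices to show that the function
$f_0=\sum_i 1_{t_iA_i}$ satisfies $f_0\prec9\cdot1_V$.

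Choose a nonempty finite set $F\subseteq G$ with $|E^2F|\leq2|F|$. Since the $A_i$ are pairwise disjoint and $E$ is
symmetric, we have $\sum_{t\in F}f_0(tx)\leq|A|_{EF,x}$. Thus by \eqref{E-Hall} the inequality
\begin{equation}\label{E-Folner}
4\sum_{t\in F}t^{-1}f\leq\sum_{t\in E^2F}t^{-1}1_V
\end{equation}
holds for $f=f_0$. By Lemma~\ref{L-thicken} it also holds for $f=\sum_i 1_{N_i}$ for suitable closed neighbourhoods
$N_i\subseteq V$ of the sets $t_iA_i$. Take continuous functions $\chi_i$ with $1_{t_iA_i}\leq\chi_i\leq1_{N_i}$ and set
$\varphi=\theta+\sum_i\chi_i$. Then $\{\varphi>0\}=V$ and $f_0\leq\lfloor\varphi\rfloor\leq\sum_i 1_{N_i}$, so that
\eqref{E-Folner} holds for the upper semicontinuous function $f=\lfloor\varphi\rfloor$.

Both $f$ and $1_V$ are functions on the factor generated by $\varphi$, and there \eqref{E-Folner} and \eqref{E-translate}
give $4|F|f\prec2|F|1_V$. Choosing $k$ with $2|F|\leq2^k\leq4|F|$, we get $2^kf\prec2^k1_V$ and hence $f\prec9\cdot1_V$ by
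Proposition~\ref{P-nine}. Pulling this back to $X$ finishes the proof.
\end{proof}

\section{Division near a small set and the comparison theorem}\label{S-division}

We now construct the set $V$ to which Theorem~\ref{T-ten} will be applied.

\begin{lemma}\label{L-Mobius}
Let $S$ be a finite set and $N\in\Nb$. Then there are $u_s\in\mathrm{PSL}_2(\Rb)$ for $s\in S$ which freely generate a
free group $\Phi$, have no pole in $[0,N]$, and satisfy $t-2<u_s(t)<t-1$ for all $t\in[0,N]$. The stabilizer in $\Phi$
of every real number is cyclic.
\end{lemma}

\begin{proof}
Since $\mathrm{PSL}_2(\Rb)$ contains free groups of every finite rank, each nontrivial reduced word defines a nonconstant
real analytic map on the connected manifold $\mathrm{PSL}_2(\Rb)^S$. By the Baire category theorem the tuples satisfying
no relation are dense, and we take one whose entries are close to $t\mapsto t-\frac32$. Point stabilizers in
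$\mathrm{PSL}_2(\Rb)$ are solvable, and a solvable subgroup of a free group is cyclic.
\end{proof}

It is important in the following proposition that $\eps$ does not depend on $B$.

\begin{proposition}\label{P-division}
Suppose that $G$ is finitely generated, and let $0<\gamma\leq1$ and $q\in\Nb$. Then there is an $\eps>0$ with the following
property. For every closed set $A$ with $\capa(A)<\eps$ and every open set $B$ with $\inf_{\mu\in M_G(X)}\mu(B)\geq\gamma$
there are an open set $V$ and a nonempty finite set $\Lambda\subseteq G$ such that
\begin{enumerate}
\item every $f\in\cU$ with $f\prec q1_V$ satisfies $f\prec1_B$, and
\item $4|A|_{\Lambda,x}\leq|V|_{\Lambda,x}$ for all $x\in X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a finite symmetric generating set $S$ and write $D_k$ for the ball of radius $k$ about $e$ in the word metric. Choose an
integer $r\geq16q/\gamma$, and set
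\[
D=D_{2r+2},\qquad \eps=\frac{\gamma}{24|D|} .
\]
Let $A$ and $B$ be as in the statement, and take a closed neighbourhood $A^+$ of $A$ with $\capa(A^+)<\eps$. By
\eqref{E-density} there is a nonempty finite set $\Lambda\subseteq G$ such that, writing
$\partial\Lambda=\{g\in\Lambda:Sg\not\subseteq\Lambda\}$, we have
\begin{equation}\label{E-window}
|\partial\Lambda|\leq\eps|\Lambda|,\qquad |A^+|_{\Lambda,x}\leq\eps|\Lambda|,\qquad
|B|_{\Lambda,x}\geq\tfrac34\gamma|\Lambda|
\end{equation}
for all $x\in X$. Choose $R$ with $\Lambda\Lambda^{-1}\subseteq D_R$, put $N=2R+1$, and take $u_s$ and $\Phi$ as in
Lemma~\ref{L-Mobius}. As $\Phi$ is countable and each of its nontrivial elements has at most two fixed points, we can
recursively choose $t_j\in(jr,jr+1)$ for $j\geq0$ so that no nontrivial element of $\Phi$ maps a point of
$T=\{t_0,t_1,\dots\}$ into $T$.

\smallskip
\emph{The height function.}
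Let $\psi_0:X\to[0,N]$ be continuous, equal to $N$ on $A$, and zero off $A^+$. Define continuous functions $X\to[0,N]$ by
\[
\psi_{k+1}(x)=\max\big(\{\psi_0(x)\}\cup\{u_s(\psi_k(sx)):s\in S\}\big).
\]
The $u_s$ are increasing on $[0,N]$, and so the sequence $(\psi_k)$ is increasing. If $k\geq1$ and $\psi_{k+1}(x)>\psi_k(x)$,
then $\psi_{k+1}(x)=u_s(\psi_k(sx))$ for some $s$ with $\psi_k(sx)>\psi_{k-1}(sx)$. By induction, $\psi_{k+1}(x)>\psi_k(x)$
thus implies $\psi_{k+1}(x)<N-k$. Consequently the continuous function $\psi=\psi_N$ satisfies
\[
\psi(x)=\max\big(\{\psi_0(x)\}\cup\{u_s(\psi(sx)):s\in S\}\big).
\]
In particular $\psi=N$ on $A$ and $\psi(x)>\psi(sx)-2$ for $s\in S$, so that
\begin{equation}\label{E-positive}
\Lambda x\cap A\neq\emptyset\quad\Longrightarrow\quad\psi>0\text{ on }\Lambda x .
\end{equation}

Say that $s\in S$ is \emph{tight} at $x$ if $\psi(x)=u_s(\psi(sx))$. In this case $1<\psi(sx)-\psi(x)<2$. Some generator is
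tight at each point of the open set $\{\psi>0\}\setminus A^+$. Let $O$ consist of the points $x$ in this open set for which
$\psi(x)\notin T$ and exactly one generator $s(x)$ is tight. Since failing to be tight is an open condition, $O$ is open and
$x\mapsto s(x)$ is locally constant on $O$. Put $\sigma(x)=s(x)x$ for $x\in O$.

\smallskip
\emph{The set $V$.}
Consider the open set $B^\circ=\{y\in B:Dy\subseteq O\}$. Given $y\in B^\circ$, let $j$ be least such that $\psi(y)<t_j$, and
apply $\sigma$ repeatedly to $y$ until the value of $\psi$ first exceeds $t_{j+1}$. This takes at most $2r+2$ steps, and so the
path stays in $O$. It ends at $\rho(y)y$, where $\rho(y)\in D$ is the product of the generators used. As $\psi$ avoids $T$ on $O$,
the function $\rho$ is locally constant. The open sets $B_g=\rho^{-1}(g)$ for $g\in D$ thus partition $B^\circ$. Define
\[
h=\sum_{g\in D}1_{gB_g},\qquad V=\{x\in X:h(x)\geq q\} .
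\]
Then $V$ is open and $q1_V\leq h$, and so (i) follows from \eqref{E-translate}.

\smallskip
\emph{Counting ties.}
To prove (ii), fix $x\in X$. We may assume that $\Lambda x$ meets $A$, so that $\psi>0$ on $\Lambda x$ by \eqref{E-positive}.
Form the labelled directed graph with vertex set $\Lambda$ which has an edge labelled $s$ from $g$ to $sg$ whenever
$sg\in\Lambda$ and $s$ is tight at $gx$. We call $\psi(gx)$ the height of $g$. To an undirected path in this graph we associate
the ordered product in $\Phi$ in which an edge labelled $s$ contributes $u_s$ when traversed forwards and $u_s^{-1}$ when
traversed backwards. This element maps the height of the final vertex to that of the initial vertex.
Each vertex has at most one incoming and at most one outgoing edge with a given label, and so a path without backtracking gives
a reduced word. There are two consequences for each connected component. First, it contains at most one vertex with height
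in $T$. Second, its fundamental group embeds into a point stabilizer in $\Phi$ and hence is cyclic, so that the component has
no more edges than vertices.

Put $\Lambda_0=\partial\Lambda\cup\{g\in\Lambda:gx\in A^+\}$, which has at most $2\eps|\Lambda|$ elements. Every vertex outside
of $\Lambda_0$ has an outgoing edge, and there are at most $|\Lambda|$ edges in total. Therefore at most $|\Lambda_0|$ vertices
have two or more outgoing edges. Also, a vertex of greatest height in a component has no outgoing edge, so there are at most
$|\Lambda_0|$ components and hence at most $|\Lambda_0|$ vertices with height in $T$. Altogether, at most $6\eps|\Lambda|$
elements $g\in\Lambda$ satisfy $g\in\partial\Lambda$ or $gx\notin O$. Now let
\[
P=\{g\in\Lambda:Dg\subseteq\Lambda\text{ and }gx\in B^\circ\} .
\]
If $g\in\Lambda\setminus P$ and $gx\in B$ then $Dg$ contains one of the elements just counted. Thus, by \eqref{E-window},
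\begin{equation}\label{E-P}
|P|\geq\big(\tfrac34\gamma-6\eps|D|\big)|\Lambda|=\tfrac12\gamma|\Lambda| .
\end{equation}

\smallskip
\emph{Counting endpoints.}
For $g\in P$ the path defining $\rho(gx)$ is a directed path in our graph from $g$ to $\rho(gx)g$. Let $Q\subseteq\Lambda$ be the
set of endpoints of these paths, and for each $w\in Q$ choose one of the paths ending at $w$. With $j$ as in the definition of
$\rho$, its heights rise from below $t_j$ to above $t_{j+1}$ in steps smaller than $2$, and so more than $(r-3)/2\geq r/4$ of its
vertices have height in $(t_j,t_{j+1})$. Any one of these vertices determines $w$, which is found by following $\sigma$ until the
next element of $T$ has been passed. Therefore $|Q|\leq4|\Lambda|/r$.

A given $w\in Q$ is the endpoint for at most $h(wx)$ elements of $P$. This number is at most $|D|$, and it is less than $q$
unless $wx\in V$. Hence
\[
|P|\leq q|Q|+|D|\,|V|_{\Lambda,x}\leq\tfrac14\gamma|\Lambda|+|D|\,|V|_{\Lambda,x} .
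\]
Combining this with \eqref{E-P} and \eqref{E-window} we obtain
\[
|V|_{\Lambda,x}\geq\frac{\gamma|\Lambda|}{4|D|}=6\eps|\Lambda|\geq4|A|_{\Lambda,x} ,
\]
which is (ii).
\end{proof}

\begin{theorem}\label{T-comparison}
Let $G\curvearrowright X$ be an action of a countable amenable group on a compact metrizable space. Let $A$ be closed and $B$
open with $\mu(A)<\mu(B)$ for all $\mu\in M_G(X)$. Then $A\prec B$. In particular, the action has comparison.
\end{theorem}

\begin{proof}
As $G_0$ ranges over the finitely generated subgroups of $G$, the compact sets $\{\mu\in M_{G_0}(X):\mu(A)\geq\mu(B)\}$ form a
downward directed family with empty intersection. One of them is therefore empty, and so we may assume that $G$ is finitely
generated.

Take $\gamma$ as in Lemma~\ref{L-greedy}, then $\eps$ as in Proposition~\ref{P-division} for $\gamma$ and $q=10$, and then $A'$
and $B'$ as in Lemma~\ref{L-greedy} for this $\eps$. Apply Proposition~\ref{P-division} to $A'$ and $B'$ to get $V$ and $\Lambda$.
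Theorem~\ref{T-ten} gives $1_{A'}\prec10\cdot1_V$. Hence $A'\prec B'$, and so $A\prec B$.
\end{proof}

\section{Almost one-to-one factors and the uniform Rokhlin property}\label{S-URP}

We begin by showing that, up to a set of small capacity, a real function which is moved by a group element can be traded for a
colouring with a bounded number of colours. The function $n$ in the proof is a variant of the one in Lindenstrauss's topological
Rokhlin lemma (Lemma~3.3 of \cite{Lin99}). For $s\in G\setminus\{e\}$ put $q_s=2^m$ if $s$ has finite order $m$ and $q_s=6$
otherwise.

\begin{lemma}\label{L-colour}
Let $s\in G\setminus\{e\}$ and $\eps>0$, and let $h:X\to\Rb$ be a continuous function such that
$\capa(\{x:h(sx)=h(x)\})<\eps$. Then there are an open set $O$ with $\capa(X\setminus O)\leq q_s\eps$ and a locally constant map
$\chi:O\to\{1,\dots,q_s\}$ such that $\chi(sx)\neq\chi(x)$ whenever $x,sx\in O$.
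\end{lemma}

\begin{proof}
Put $\Delta(x)=h(sx)-h(x)$. If $s$ has finite order $m$, let $O$ be the set where $\Delta(s^jx)\neq0$ for all $j$, and colour
$x\in O$ by $(\sgn\Delta(s^jx))_{j\in\Zb/m\Zb}$. This tuple is not constant, as the numbers $\Delta(s^jx)$ sum to zero, and so it
differs from its shift.

Suppose now that $s$ has infinite order. Choose $\delta>0$ so that $Z_0=\{|\Delta|\leq\delta\}$ has capacity less than $\eps$, and
put $Z=Z_0\cup sZ_0$. Take a continuous function $w:X\to[0,1]$ which is $1$ where $\Delta(x)\Delta(s^{-1}x)\geq\delta^2$ and $0$
where $\Delta(x)\Delta(s^{-1}x)\leq\delta^2/2$. Along a segment of an $s$-orbit on which $w>0$, the increments of $h$ have the same
sign and are bounded away from zero. Such segments therefore have bounded length, and so
\[
n(x)=\sum_{k\geq0}w(x)w(s^{-1}x)\cdots w(s^{-k}x)
\]
defines a continuous function. It satisfies $n(x)=w(x)(1+n(s^{-1}x))$. Note that for $x\notin Z$ we have $w(x)=1$ if $\Delta(x)$
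and $\Delta(s^{-1}x)$ have the same sign and $w(x)=0$ otherwise.

Let $W$ be the closed set on which $\sqrt2\,n\in\Zb+\frac12$. For $x\in W$ let $k\geq0$ be least such that $x'=s^{-k}x$ satisfies
$w(x')<1$. Then $n(x)=n(x')+k$. Since $\sqrt2$ is irrational, $n(x')$ is nonzero and determines $k$. Thus $0<w(x')<1$, so that
$x'\in Z$, and the piecewise translation $x\mapsto x'$ is injective. It follows that $\capa(W)\leq\capa(Z)$. Put
$O=X\setminus(Z\cup W)$, whose complement has capacity at most $4\eps$, and colour $x\in O$ by the pair consisting of
$\sgn\Delta(x)$ and the residue of $\lfloor\sqrt2\,n(x)+\frac12\rfloor$ modulo $3$. If $x,sx\in O$ have the same sign then
$n(sx)=n(x)+1$, and so the residues differ.
\end{proof}

\begin{theorem}\label{T-URP}
Suppose that for every $s\in G\setminus\{e\}$ and $\eps>0$ there is a continuous function $h:X\to\Rb$ such that
$\capa(\{x:h(sx)=h(x)\})<\eps$. Then the action has the uniform Rokhlin property.
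\end{theorem}

\begin{proof}
Let $G$ act on $\Omega=\prod_{s\neq e}\{1,\dots,q_s\}^G$ by $(ty)_s(g)=y_s(gt)$. The set $Y$ of all $y\in\Omega$ such that
$y_s(sg)\neq y_s(g)$ for all $s\neq e$ and $g\in G$ is a nonempty zero-dimensional subsystem on which the action is free.
Let $K\subseteq G$ be finite and $\delta>0$. By Theorem~3.13 of \cite{KerSza20} and its proof, there are a castle
$\{(V_i,S_i)\}_{i\in I}$ in $Y$ with clopen levels and $|KS_i\Delta S_i|<\delta|S_i|$, and a nonempty finite set $F\subseteq G$,
such that $C=\bigcup_i S_iV_i$ satisfies $|C|_{F,y}\geq(1-\delta/2)|F|$ for all $y\in Y$.

Extend each $V_i$ to a clopen subset of $\Omega$, keeping the same notation. The set $N$ of all $y\in\Omega$ which lie in at most
one of the levels and satisfy $|C|_{F,y}\geq(1-\delta/2)|F|$ is a clopen neighbourhood of $Y$. By compactness there is a finite set
$E\subseteq G$ containing $e$ such that $y\in N$ whenever $y_s(sg)\neq y_s(g)$ for all $s\in E\setminus\{e\}$ and $g\in E$. We may
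also assume that the sets $V_i$ depend only on the coordinates $y_s(g)$ with $s,g\in E$.

For $s\in E\setminus\{e\}$ take a colouring $\chi_s$ on an open set $O_s$ as in Lemma~\ref{L-colour}. Since $E$ is already fixed, we
can arrange that the complement of the open set
\[
O=\{x\in X:E^2x\subseteq O_s\text{ for all }s\in E\setminus\{e\}\}
\]
has capacity as small as we wish. Extend $\chi_s$ by $1$ off $O_s$, put $\chi_s=1$ for $s\notin E$, and define an equivariant Borel
map $\pi:X\to\Omega$ by $\pi(x)_s(g)=\chi_s(gx)$. Then $\pi(O)\subseteq N$, and the sets
\[
U_i=\pi^{-1}(V_i)\cap O\cap\bigcap_{t\in S_i}t^{-1}O
\]
are open. It follows that $\{(U_i,S_i)\}_{i\in I}$ is an open castle. For $\mu\in M_G(X)$, averaging over $F$ gives
$\mu(\pi^{-1}(C))\geq(1-\delta/2)\mu(O)$, and the part of $\pi^{-1}(C)$ not covered by our castle has measure at most
$\sum_i|S_i|(|S_i|+1)\mu(X\setminus O)$. The complement of the castle therefore has capacity less than $\delta$ once
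$\capa(X\setminus O)$ is small enough.
\end{proof}

A factor map between minimal actions is \emph{almost one-to-one} if at least one of its fibres is a singleton.

\begin{theorem}\label{T-almost 11}
Let $G\curvearrowright X$ be a minimal action on an infinite space, and suppose that each of its almost one-to-one factors is
essentially free. Then the action has the uniform Rokhlin property.
\end{theorem}

\begin{proof}
Let $s\neq e$ and $\eps>0$. Fix an $x_0\in X$. Its orbit is infinite and so $\capa(\{x_0\})=0$. We can thus find a continuous
function $\varphi:X\to[0,1]$ with $\varphi^{-1}(1)=\{x_0\}$ and $\capa(\{\varphi>0\})<\eps$. The map $\pi:X\to Y$ onto the factor
generated by $\varphi$ has $\{x_0\}$ as a fibre, and so $Y$ is essentially free.

Choose an open neighbourhood $U\subseteq Y$ of the fixed point set of $s$ with $\capa(U)<\eps$, and cover $Y\setminus U$ by finitely
many open sets, each disjoint from its image under $s$. By Lemma~\ref{L-walls} there is a closed set $W\subseteq Y$ with
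$W\prec\{\varphi>0\}$ such that $Y\setminus(U\cup\interior W)$ is a finite disjoint union of closed sets, each disjoint from its image
under $s$. Let $h:Y\to\Rb$ be a continuous function taking distinct constant values on these sets. Then $h\circ\pi$ can agree at $x$
and $sx$ only if $x$ or $sx$ lies in $\pi^{-1}(U\cup W)$, and the set of such $x$ has capacity less than $4\eps$.
Theorem~\ref{T-URP} now applies.
\end{proof}

\begin{remark}\label{R-examples}
For infinite $G$, each of the following conditions on a free minimal action ensures that all of its almost one-to-one factors are
essentially free.
\begin{enumerate}
\item No two distinct points in the same orbit are proximal. This is the case when the action is distal.
Indeed if $\{x_0\}$ is a fibre of $\pi$ and $\pi(sx)=\pi(x)$, then choosing $t_n\in G$ with $t_nx\to x_0$ gives $t_nsx\to x_0$, so
that $x$ and $sx$ are proximal.
\item Every $s\neq e$ acts as a minimal homeomorphism. Then $s$ acts minimally on every factor, and an almost one-to-one factor is
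infinite.
\item Every topologically free minimal action of $G$ is essentially free. Indeed the image of a singleton fibre has trivial
stabilizer, and so an almost one-to-one factor is topologically free.
\end{enumerate}
\end{remark}

\section{Applications to classifiability}\label{S-applications}

In this section $G$ is infinite. For a free minimal action the crossed product $C(X)\rtimes G$ is simple, separable, unital, and
nuclear, and it satisfies the UCT \cite{Tu99}. If it is $\cZ$-stable then it has finite nuclear dimension \cite{CETWW21}, and so it
belongs to the class of C$^*$-algebras classified by the Elliott invariant in Corollary~D of \cite{TikWhiWin17}. In that case we
call it \emph{classifiable}.

\begin{corollary}\label{C-af}
A free action $G\curvearrowright X$ is almost finite if and only if it has the small boundary property. If a free minimal action has
the small boundary property then $C(X)\rtimes G$ is classifiable.
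\end{corollary}

\begin{proof}
By Theorem~6.1 of \cite{KerSza20}, a free action is almost finite if and only if it has the small boundary property and comparison.
The latter is automatic by Theorem~\ref{T-comparison}. By Theorem~12.4 of \cite{Ker20}, the crossed product of an almost finite free
minimal action is $\cZ$-stable.
\end{proof}

\begin{corollary}\label{C-mdim}
Let $G\curvearrowright X$ be a free minimal action whose almost one-to-one factors are all essentially free. Then the following are
equivalent:
\begin{enumerate}
\item the action has mean dimension zero,
\item the action has the small boundary property,
\item the action is almost finite.
\end{enumerate}
\end{corollary}

\begin{proof}
The action has the uniform Rokhlin property by Theorem~\ref{T-almost 11}. Under this property the mean dimension agrees with
Meyerovitch's dynamical dimension (Section~9 of \cite{Mey26}), and the latter vanishes exactly when the action has the small boundary
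property (Theorem~5.1 of \cite{Mey26}). This gives (i)$\Leftrightarrow$(ii), while (ii)$\Leftrightarrow$(iii) is
Corollary~\ref{C-af}.
\end{proof}

\begin{corollary}\label{C-distal}
Every free minimal distal action $G\curvearrowright X$ is almost finite, and its crossed product is classifiable.
\end{corollary}

\begin{proof}
Distal actions have zero topological entropy (Section~8 of \cite{KerLi13}) and hence mean dimension zero \cite{LinWei00}. Now apply
Remark~\ref{R-examples}(i) and Corollaries~\ref{C-mdim} and \ref{C-af}.
\end{proof}

\begin{remark}
The results also apply in positive mean dimension. Niu showed that a free minimal action with the uniform Rokhlin property and Cuntz
comparison of open sets has a crossed product whose radius of comparison is at most half the mean dimension \cite{Niu22}. The second
hypothesis follows from comparison, and so by Theorem~\ref{T-comparison} it can be omitted. In particular the bound holds for all of
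the actions in Corollary~\ref{C-mdim}. Whether every free minimal action of an amenable group has the uniform Rokhlin property
remains open. By Theorem~\ref{T-URP} this comes down to finding, for a single group element $s\neq e$, a continuous function $h$ such
that $h(sx)\neq h(x)$ outside of a set of arbitrarily small capacity.
\end{remark}

\end{document}
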